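\documentclass[reqno,12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand\Var{\mathrm{Var}}
\newcommand\Covar{\mathrm{Covar}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\M{\mathcal{M}}
\newcommand\cS{\mathcal{S}}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\one{\mathbf{1}}
\newcommand\leg[2]{\Big(\frac{#1}{#2}\Big)}

\begin{document}

\title[The M\"obius function in short intervals]{The M\"obius function in short intervals over every finite field of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be any odd prime power. We prove the Good--Churchhouse formula for the variance of the M\"obius function in short intervals of $\F_q[T]$, with $q$ fixed and the degree $n$ tending to infinity, for all intervals of size up to $q^{\delta n}$. Here $\delta>0$ depends only on the characteristic, and $q$ is not assumed to be large. We also show that the higher moments have Gaussian order of magnitude, and that Rodgers' principle, by which only diagonal terms contribute to a covariance, holds at fixed $q$ for a class of factorization functions.

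The main step is a power saving in the two-point Chowla conjecture for every odd $q$. We obtain it by covering the polynomials of degree $n$ evenly with lines along which the M\"obius function is a character to a smooth modulus.
\end{abstract}

\maketitle

\section{Background and motivation}
\label{sec:1}

This paper is about the size of sums of the M\"obius function over random short intervals, in a polynomial ring whose field of constants is fixed and may be as small as $\F_3$. We first describe the conjecture at issue and what is known about it. Our results are stated in section \ref{sec:3}; the principal ones are Theorems \ref{thm:var} and \ref{thm:chowla}. The new ingredient in their proof is Proposition \ref{prop:cover}, which says that two related derivatives are simultaneously smooth as often as one would expect.

Over the integers the problem is the following.

\begin{conj}[Good--Churchhouse \cite{GoCh}]
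\label{conj:GC}
Let $H=X^\delta$ with $\delta\in(0,1)$ fixed. As $X\to\infty$,
$$
\frac1X\int_X^{2X}\Big(\sum_{x\le n\le x+H}\mu(n)\Big)^2dx\sim\frac{H}{\zeta(2)}.
$$
\end{conj}

This is not known for any $\delta$. The right hand side is the contribution of the diagonal. To dispose of the other terms one at a time, one needs a power saving in the correlations $\sum\mu(n)\mu(n+k)$. The line of work that began with Tao \cite{Tao} has recently produced savings of a power of $\log X$ in correlations of this kind \cite{OAI}, but savings of that size reach only intervals of polylogarithmic length.

Let $q$ be a power of an odd prime $p$. Following Rodgers \cite{Ro}, we write $\M_n$ for the monic polynomials of degree $n$ in $\F_q[T]$, and
$$
I(f;h):=\{g:\ \deg(f-g)\le h\}
$$
for the interval of size $q^{h+1}$ around $f\in\M_n$. The symbols $\E$, $\Var$ and $\Covar$ refer to the uniform measure. The analogue of $1/\zeta(2)$ is $1-1/q$, so the analogue of Conjecture \ref{conj:GC} reads
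\begin{equation}
\label{eq:GC}
\Var_{f\in\M_n}\Big(\sum_{g\in I(f;h)}\mu(g)\Big)\sim\Big(1-\frac1q\Big)q^{h+1},\qquad h\sim\delta n,\quad n\to\infty .
\end{equation}

In the opposite limit, with $n$ fixed and $q\to\infty$, the variance was found by Keating and Rudnick \cite{KeRu} and by Bae, Cha and Jung \cite{BaChJu}. Rodgers \cite{Ro} then treated all \emph{factorization functions}, that is, functions that depend only on the degrees and exponents of the prime factors. Each is the sum of a regular part, whose variance is negligible, and an oscillatory part, for which only the diagonal contributes. The model for the oscillatory part is $\mu$. At the end of his paper Rodgers asks what becomes of this picture when $q$ is fixed and $n\to\infty$.

In that limit the Riemann hypothesis gives the upper bound $q^{h+o(n)}$ for the variance; see Gorodetsky \cite{Go}. Sawin and Shusterman \cite{SaSh} proved the two-point Chowla conjecture with a power saving when $q>4\mathrm{e}^2p^2$, and this gives \eqref{eq:GC} for small $\delta$ over those fields. Gou, Wang and Xu \cite{GWX} have estimated two-point correlations, and deduced asymptotics for prime pairs, for odd $q>10^{200}$. Both arguments are cohomological, and need $q$ to be large enough to overcome exponentially large Betti numbers. For arbitrary $q$, Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} proved the logarithmically averaged two-point conjecture, which is far from the power saving required here.

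We prove \eqref{eq:GC} for small $\delta$ and every odd $q$. The only deep input is Weil's Riemann hypothesis for curves.

\section{The M\"obius function and the derivative}
\label{sec:2}

\subsection{}
Our starting point is an observation of Sawin and Shusterman \cite{SaSh}, which is closely related to work of Conrad, Conrad and Gross \cite{CCG}: along a `line' $s\mapsto f+Ds^p$, the M\"obius function is essentially a shifted quadratic character. We use it in the following form.

\begin{lem}
\label{lem:line}
Let $f$ be monic, and suppose that $W:=f'D-fD'$ is non-zero. For each prime $P\mid DW$ there is a function $\phi_P:\F_q[T]/(P)\to\{0,\pm1\}$ such that
$$
\mu(f+Ds^p)=\pm\prod_{P\mid DW}\phi_P(s)\qquad\text{whenever }\deg(Ds^p)<\deg f,
$$
with a sign independent of $s$. If $P\nmid D$ and $P$ divides $W$ exactly once, one may take $\phi_P(s)=\big(\frac{f+Ds^p}{P}\big)$.
\end{lem}

\begin{proof}
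Put $f_s=f+Ds^p$, so that $f_s'D-f_sD'=W$. Suppose first that $(f,D)=1$. Pellet's formula expresses $\mu(f_s)$ through the quadratic character of the discriminant. Together with quadratic reciprocity it gives
$$
\mu(f_s)=\pm\leg{f_s'}{f_s}=\pm\leg{DW}{f_s}=\pm\prod_{P\mid DW}\leg{f_s}{P}^{\mathrm{ord}_P(DW)},
$$
where no sign depends on $s$. In general let $G=(f,D)$, apply this to $f/G$ and $D/G$, and use $\mu(f_s)=\mu(G)\mu(f_s/G)\prod_{P\mid G}\one[P\nmid f_s/G]$.
\end{proof}

\subsection{}
If $\deg f=n$, the variable $s$ has degree at most $n/p$, while a product of two M\"obius functions has a modulus of degree about $2n$. For small $q$ no general bound is available for character sums this short. The exception is a smooth modulus, where the $q$-analogue of van der Corput's method applies, as in Heath-Brown \cite{HB} and Graham and Ringrose \cite{GrRi}.

In any one direction $D$, only a small proportion of the lines have a smooth modulus. We will therefore vary the direction, and show that the good lines from all directions together cover $\M_n$ evenly. We take $D=v^{p-1}$. Up to small factors, the moduli attached to $f$ and $f+k$ are then
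$$
(vf)'\qquad\text{and}\qquad (vf)'+(vk)'.
$$
So we need pairs of smooth derivatives lying close together. Derivatives have density about $q^{-n/p}$ among all polynomials, and this is too thin for the Riemann hypothesis to control their smoothness in typical short intervals. It does control their smoothness in certain larger sets, namely the orbits of short intervals under multiplication by $p$-th powers. We gain access to these sets by choosing $v$ so that $(vf)'$ is divisible by $u^p$, for a random prime $u$. Averaging over a prime factor in this way is in the spirit of Matom\"aki and Radziwi\l\l\ \cite{MaRa}.

\section{A statement of results}
\label{sec:3}

\subsection{}
In each theorem $q$ is an arbitrary fixed power of an odd prime $p$.

\begin{thm}
\label{thm:var}
There is $\delta=\delta(p)>0$ such that, uniformly for $0\le h\le\delta n$,
$$
\Var_{f\in\M_n}\Big(\sum_{g\in I(f;h)}\mu(g)\Big)=\Big(1-\frac1q\Big)q^{h+1}+O_q(q^{-\delta n}).
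$$
\end{thm}

This comes from a power saving in the two-point Chowla conjecture.

\begin{thm}
\label{thm:chowla}
There is $\eta=\eta(p)>0$ with the following property. If $A_1,A_2,B_1,B_2$ have degree at most $\eta n$, with $A_1,A_2$ monic and $A_1B_2\ne A_2B_1$, then
$$
\sum_{g\in\M_n}\mu(A_1g+B_1)\,\mu(A_2g+B_2)\ll_q q^{(1-\eta)n}.
$$
\end{thm}

\subsection{}
For one fixed field, the method bounds moments of every order.

\begin{thm}
\label{thm:moments}
There is $C=C(p)$, and for each integer $r\ge1$ there is $\delta_r=\delta_r(p)>0$, such that for all sufficiently large $n$ and $0\le h\le\delta_rn$,
$$
\E_{f\in\M_n}\Big|\sum_{g\in I(f;h)}\mu(g)\Big|^{2r}\le\big(Cr\,q^{h+1}\big)^r .
$$
\end{thm}

By the Paley--Zygmund inequality, it follows that in the common range of Theorems \ref{thm:var} and \ref{thm:moments} (with $r=2$) the sum exceeds $\frac12q^{(h+1)/2}$ in absolute value for a positive proportion of intervals.

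\subsection{}
We can also treat more general arithmetic functions. Consider
\begin{equation}
\label{eq:a}
a(f)=\mu(f)\sum_{\substack{D\mid f\\ \deg D\le\delta n}}\alpha(D).
\end{equation}
As $\alpha$ runs over factorization functions, these make up the span of the characters $X^\lambda(f)$ of the symmetric group for which $\lambda$ has at least $(1-\delta)n$ parts; see \cite[sections 3 and 5]{Ro}.

\begin{thm}
\label{thm:covar}
There is $\delta=\delta(p)>0$ with the following property. Let $a$ be given by \eqref{eq:a} with $|\alpha|\le1$. Let $b$ be either a function of the same kind, or any factorization function with $|b|\le1$ that is supported on polynomials whose prime power divisors all have degree at most $\delta n$. Then for $0\le h\le\delta n$,
$$
\Covar_{f\in\M_n}\Big(\sum_{g\in I(f;h)}a(g),\sum_{g\in I(f;h)}b(g)\Big)=q^{h+1}\,\E_{f\in\M_n}a(f)\overline{b(f)}+O_q(q^{-\delta n}).
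$$
\end{thm}

For these functions, this is the fixed $q$ form of the covariance formulas in \cite[section 10]{Ro}.

\textbf{Remark:} Our exponents are very small, and they decrease with $p$. We do not prove \eqref{eq:GC} for all $\delta<1$, nor a Gaussian limit law. The method does not cover the von Mangoldt function, or characteristic two.

\subsection{}
Section \ref{sec:4} fixes notation. We prove cancellation on good lines in section \ref{sec:5}, count smooth derivatives in section \ref{sec:6}, and show in section \ref{sec:7} that good lines cover evenly. The theorems are deduced in sections \ref{sec:8} and \ref{sec:9}.

\section{Background on forms, characters and $L$-functions}
\label{sec:4}

\subsection{}
It is convenient to treat $\infty$ as a prime of degree one. Let $\cS_a$ be the space of polynomials of degree at most $a$, regarded as binary forms of degree $a$. Thus $\infty$ divides a non-zero $x\in\cS_a$ exactly $a-\deg x$ times.

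A \emph{modulus} is an effective divisor $M=M_0\infty^\lambda$, with $M_0$ monic. It has degree $\deg M_0+\lambda$ and norm $|M|=q^{\deg M}$, and we identify it with the form $M_0\in\cS_{\deg M}$. Congruence modulo $M$ in $\cS_a$ means congruence modulo the subspace $M\cS_{a-\deg M}$. For $x\in\cS_a$ put $x^*=Z^ax(1/Z)$. The reduction map
$$
x\mapsto(x,x^*)\in\cO_M:=\F_q[T]/(M_0)\times\F_q[Z]/(Z^\lambda)
$$
respects products of forms, and it is onto if $a\ge\deg M-1$. We write $\varphi(M)=|\cO_M^\times|$. A polynomial or modulus is \emph{$y$-smooth} if all of its prime factors have degree at most $y$.

A linear functional on $\cS_a$ has \emph{period} $M$ if it vanishes on $M\cS_{a-\deg M}$. Two coprime forms of degrees $a_1,a_2$ generate all forms of degree at least $a_1+a_2-1$. This has two consequences.

\begin{enumerate}
\item[(F1)] If a functional on $\cS_a$ has periods $M_1$ and $M_2$, with $\deg(M_1M_2)\le a$, then it has period $\gcd(M_1,M_2)$.
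\item[(F2)] Let $Y\subset\cS_a$ be a non-zero subspace, and let $b\ge a$. A functional on $\cS_{a+b}$ that vanishes on $Y\cdot\cS_b$ has period $\gcd(Y)$, and the degree of this period is at most the codimension of $Y$.
\end{enumerate}
For (F2), extend scalars to $\overline{\F}_q$ and choose two elements of $Y$ whose greatest common divisor is $\gcd(Y)$.

\subsection{}
If $p\mid N$, differentiation maps $\cS_N$ to $\cS_{N-2}$. We call the elements of its image \emph{exact}. They form the kernel of the Cartier operator
$$
\cC:\cS_{N-2}\to\cS_{N/p-2},\qquad \cC\Big(\sum_ix_iT^i\Big)=\sum_ix_{pi+p-1}^{1/p}T^i .
$$
This map is additive and onto, and $\cC(A^px)=A\,\cC(x)$ for every form $A$.

\subsection{}
A non-trivial character $\chi$ of $\cO_M^\times/\F_q^\times$ defines a completely multiplicative function on moduli, which vanishes on those not coprime to $M$. It is a ray class character. Its $L$-function is a polynomial of degree less than $\deg M$, and by Weil's theorem \cite{We} the inverse roots have absolute value at most $\sqrt q$. Hence
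\begin{equation}
\label{eq:RH}
\sum_{\deg P=i}\chi(P)\ll\frac{\deg M}{i}\,q^{i/2}.
\end{equation}
In particular this applies to any non-trivial character of the pair $(P\bmod M_0,\ P^*\bmod Z^\lambda)$, for $P$ monic irreducible.

\subsection{}
Fix an integer $R\ge2$, and then fix $\varepsilon>0$ sufficiently small in terms of $p$ and $R$. Except in the proof of Theorem \ref{thm:moments} we need only $R=2$. For large $n$ put
\begin{gather*}
y=\lfloor n/20p\rfloor,\qquad e=\varepsilon n+O(1)\ \text{ with }\ p\mid n+e,\\
d=\lfloor\varepsilon^2n\rfloor,\qquad K=\lfloor\varepsilon^3n\rfloor,\qquad J=\lfloor\varepsilon^4n\rfloor,\qquad\rho=\lfloor\varepsilon^5n\rfloor .
\end{gather*}
Implied constants in exponents and in bounds for degrees depend only on $p$. Thus, for example, $q^{-d+O(K)}$ is exponentially small. Other implied constants, and terms $o(n)$, may depend on $q$, $R$ and $\varepsilon$. A modulus $M$ of degree $O(n)$ has $q^{o(n)}$ divisors, and $|M|/\varphi(M)=q^{o(n)}$.

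\section{A weight for smooth polynomials, and a bound for character sums}
\label{sec:5}

\subsection{}
Let $r_j$ count the monic polynomials of degree $j$ whose prime factors all have degree greater than $y$, and let $r_j'$ count those among them that are $3y$-smooth. For $y<j\le2n$ we have
$$
q^j/y\ll_p r_j'\le r_j\ll_p q^j/y .
$$
Indeed, such a polynomial has $s=O_p(1)$ prime factors. There are at most $j^{s-1}$ choices for their degrees, and each choice contributes $\asymp_pq^j/y^s$. This gives the upper bound. For the lower bound take $s=1$ if $j\le3y$. Otherwise take $s=\lceil2j/5y\rceil$, so that $5y/4\le j/s\le5y/2$; there are then $\gg_py^{s-1}$ choices of degrees in $(y,3y]$.

Write a non-zero polynomial $x$ of degree at most $2n$ as $x_\flat x_\sharp$, where $x_\flat$ is $y$-smooth and $x_\sharp$ is monic with no prime factor of degree at most $y$. With $j=\deg x_\sharp$, define
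$$
\Gamma(x):=\frac{r_j}{r_j'}\,\one[x\text{ is $3y$-smooth}],\qquad\Gamma(0):=1,\qquad\gamma:=\Gamma-1 .
$$
We record three properties.
\begin{enumerate}
\item[(G1)] $0\le\Gamma\le B$, where $B$ depends only on $p$.
\item[(G2)] $\Gamma(Ax)=\Gamma(x)$ if $A\ne0$ is $y$-smooth.
\item[(G3)] $\gamma$ sums to zero over the $x$ with given $x_\flat$ and given $\deg x_\sharp$.
\end{enumerate}

\subsection{}
Once they are weighted by $\Gamma$, correlations of any order cancel.

\begin{prop}
\label{prop:cancel}
Let $v,k_1,\dots,k_R\in\cS_e$ satisfy $(v(k_1-k_i))'\ne0$ for $2\le i\le R$. Let $Q$ be monic of degree at most $e$, let $a$ be a polynomial, and let $C_i$ be a monic common divisor of $Q$ and $a+k_i$. Then for some $\kappa=\kappa(p,R)>0$,
$$
\mathop{\E}_{\substack{f\in\M_n\\ f\equiv a\ (Q)}}\ \prod_{i=1}^R\mu\Big(\frac{f+k_i}{C_i}\Big)\,\Gamma\big((v(f+k_i))'\big)\ll q^{-\kappa n}.
$$
\end{prop}

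\begin{proof}
Put $D=v^{p-1}Q^p$, and partition the range of $f$ into lines $\{f+Ds^p:s\in\cS_{10y}\}$. The polynomials $W_i=(v(f+k_i))'$ are constant on each line.

\emph{\textbf{Step 1:}} We discard the lines on which some $W_i$ has degree less than $n/2$ (or vanishes), and those on which $W_1$ has a powerful divisor of degree greater than $n/8$.

To count them put $N=n+e$. The map $f\mapsto v(f+k_i)\in\cS_N$ is injective, and differentiation on $\cS_N$ has a kernel of size $q^{N/p+1}$. The degree of an exact polynomial is never $-1$ modulo $p$. Hence the exact multiples of a polynomial $G$ with $\deg G\le N$ form a space of dimension at most $(1-1/p)(N-\deg G)+1$. It follows that $G\mid W_1$ for $O(q^N|G|^{-2/3})$ values of $f$. There are $O(q^{j/2})$ powerful $G$ of degree $j$, so the second condition removes $O(q^{N-n/48})$ values. The first removes $O(q^{e+2n/3})$. The discarded lines therefore contribute $O(q^{2e-n/48})$ to the average.

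\emph{\textbf{Step 2:}} Take a remaining line on which the weight is non-zero. Every $W_i$ is then $3y$-smooth. Apply Lemma \ref{lem:line} to $(f+k_i)/C_i$ and $D/C_i$, for which $W=C_i^{-2}v^{p-2}Q^pW_i$. The product of the M\"obius functions becomes $\pm\prod_P\phi_P(s)$, taken over the primes dividing $vQW_1\cdots W_R$. Here $\phi_P$ has period $P$ and is bounded by $1$.

Call $P$ \emph{special} if it divides $W_1$ exactly once and does not divide $vQ\prod_{i\ge2}(W_1-W_i)$. For special $P$ we have $\phi_P(s)=\big(\frac{f+Ds^p}{P}\big)$. The differences $W_1-W_i$ are non-zero and have degree at most $2e$, so the special primes have total degree at least $n/2-n/8-2Re\ge y$. Choose a product $Q_0$ of distinct special primes with $y\le\deg Q_0\le4y$. Group all the other primes into products $Q_1,\dots,Q_l$ of degree at most $6y$, with $1\le l\ll_pR$. We have to bound
$$
\Sigma=\E_{s\in\cS_{10y}}\Phi_0(s)\Phi_1(s)\cdots\Phi_l(s),\qquad\Phi_i:=\prod_{P\mid Q_i}\phi_P .
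$$

\emph{\textbf{Step 3:}} Replace $s$ by $s+h_1+\dots+h_l$, and average over $h_i\in Q_i\cS_{4y}$. The factor $\Phi_i$ does not depend on $h_i$, and each $h_i$ is uniformly distributed modulo $Q_0$. Applying Cauchy--Schwarz once in each $h_i$, and then the Chinese remainder theorem, we find
$$
|\Sigma|^{2^l}\le\prod_{P\mid Q_0}\ \mathop{\E}_{s,h_1,\dots,h_l\bmod P}\ \prod_{\omega\in\{0,1\}^l}\leg{s+\omega\cdot h}{P}.
$$
We have changed variables here, using that $s\mapsto Ds^p$ is an additive bijection modulo $P$. If $\omega\cdot h\ne0$ for all $\omega\ne0$, then $\prod_\omega(s+\omega\cdot h)$ has a simple root, and by Weil's bound the average over $s$ is at most $2^l|P|^{-1/2}$ in absolute value. The other $h$ have density at most $2^l/|P|$. Thus
$$
|\Sigma|^{2^l}\le\prod_{P\mid Q_0}2^{l+1}|P|^{-1/2}\ll q^{-y/3}.\qedhere
$$
\end{proof}

\section{Smooth derivatives}
\label{sec:6}

\subsection{}
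The Riemann hypothesis shows that $\gamma$ is nearly orthogonal to any periodic function with enough multiplicative symmetry.

\begin{lem}
\label{lem:symm}
Let $M$ be a $y$-smooth modulus with $\deg M\le a\le2n$. Suppose that $\Phi:\cO_M\to\mathbb{C}$ is invariant under a subgroup of index $I$ in $\cO_M^\times$. Then
$$
\big|\E_{x\in\cS_a}\gamma(x)\Phi(x)\big|\le q^{-a/2+o(n)}\,I^{1/2}\,\big(\E|\Phi|^2\big)^{1/2}.
$$
\end{lem}

\begin{proof}
We first show that for $b\le2n$ and any character $\chi$ to a modulus dividing $M$,
\begin{equation}
\label{eq:lindelof}
\Big|\sum_{x\in\cS_b}\gamma(x)\chi(x)\Big|\le q^{b/2+o(n)}.
\end{equation}
If $\chi$ is principal the sum vanishes by (G3), because $M$ is $y$-smooth. It also vanishes if $\chi$ is non-trivial on $\F_q^\times$. Otherwise it is a linear combination, with bounded coefficients, of the coefficients of $z^b\zeta^j$ for $0\le j\le b$ in
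$$
\prod_{\deg P\le y}\big(1-\chi(P)z^{\deg P}\big)^{-1}\prod_{y<\deg P\le y_1}\big(1-\chi(P)(\zeta z)^{\deg P}\big)^{-1},\qquad y_1\in\{3y,2n\}.
$$
Fix $0<\xi<1/2$ and take $|\zeta|=1$, $|z|=q^{-1/2-\xi}$. By \eqref{eq:RH}, the logarithm of this product is
$$
\ll_\xi1+\sum_{i\ge1}\min(q^i,nq^{i/2})\,q^{-i(1/2+\xi)}\ll_\xi n^{1-2\xi}.
$$
As $\xi$ is arbitrary, Cauchy's estimate gives \eqref{eq:lindelof}.

Now sort $x$ according to $D=\gcd(x,M)$, and write $x=Dx_1$. By (G2), $\gamma(x)=\gamma(x_1)$. The function $x_1\mapsto\Phi(Dx_1)$ on $\cO_{M/D}^\times$ is a combination of at most $I$ characters, and its mean square is at most
$$
\frac{|M|}{\varphi(M/D)}\,\E|\Phi|^2\le q^{o(n)}|D|\,\E|\Phi|^2 .
$$
By Cauchy--Schwarz and \eqref{eq:lindelof}, each $D$ contributes at most $q^{a/2+o(n)}(I\,\E|\Phi|^2)^{1/2}$ to the sum over $x$.
\end{proof}

\subsection{}
Exactness is preserved under multiplication by $p$-th powers. This is just enough symmetry for Lemma \ref{lem:symm}, even if nearly all of the leading coefficients are weighted as well.

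Let $n\le N\le2n$ with $p\mid N$, and let $1\le j\le y$. Put
$$
\ell=N/p-1-2j,\qquad\cA=\F_q[Z]/(Z^{p\ell}),\qquad G_\lambda=1+Z^\lambda\cA .
$$
The image of $x^*$ in $\cA$ records the first $p\ell$ coefficients of a form $x$.

\begin{prop}
\label{prop:invariant}
Let $L=L_0\infty^\lambda$ be a modulus with $\lambda\ge1$ and $\deg L\le j$. Let $\beta:\cA\to\mathbb{C}$ satisfy $|\beta|\le1$ and $\beta(g^p\xi)=\beta(\xi)$ for all $g\in G_\lambda$. Then for any $X_0\in\cS_N$,
$$
\E_{X\in\cS_N}\one[X\equiv X_0\ (L)]\,\gamma(X')\,\beta\big((X')^*\big)\ll q^{-j/2+O(\deg L)+o(n)}.
$$
\end{prop}

\begin{proof}
Split the class of $X_0$ into classes $X\equiv X_1$ modulo $L^p$. On such a class, $X'$ is uniformly distributed among the exact $x\equiv X_1'$ modulo $L^p$. So it suffices to bound
\begin{equation}
\label{eq:exactsum}
q^{N/p}\,\E_{x\in\cS_{N-2}}\gamma(x)\,\beta(x^*)\,\one[x\equiv X_1'\ (L^p)]\,\one[\cC x=0].
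\end{equation}

We detect the last condition by a form of the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI}. For $A\in\cS_{2j-1}$, and with $Q$ running over moduli,
$$
\one[A=0]=q^{-j}\Big(\sum_{\deg Q=j}\one[Q\mid A]-\sum_{\deg Q=j-1}\one[Q\mid A]\Big).
$$
Indeed, if $A\ne0$ the two sums are equal, by passing to the complementary divisor. If $A=0$ they differ by $q^j$. Now $\cC x\in\cS_{\ell+2j-1}$ vanishes precisely when $\infty^\ell$ divides it and the quotient $A\in\cS_{2j-1}$ is zero. At the cost of a bounded factor, we may therefore replace $\one[\cC x=0]$ in \eqref{eq:exactsum} by $\one[H\mid\cC x]$, for some modulus $H=\infty^\ell Q$ with $\deg Q\le j$. Note that $\deg H\le N/p-1-j$. Put
$$
\Phi(x)=\beta(x^*)\,\one[x\equiv X_1'\ (L^p)]\,\one[H\mid\cC x],\qquad M=(HL)^p .
$$
The modulus $M$ is $y$-smooth and has degree at most $N-p$.

We claim that $\Phi$ is a function on $\cO_M$, and that it is invariant under
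$$
U=\{g^p:\ g\in\cO_M^\times,\ g\equiv1\ (L)\}.
$$
This is clear for the first two factors. For the third, write $g=A_1/A_2$ with forms of equal degree that are coprime to $M$. If $\tilde x\equiv g^px$ modulo $M$, then $H^p$ divides $A_2^p\tilde x-A_1^px$. So $H$ divides $A_2\,\cC\tilde x-A_1\,\cC x$, which proves the claim.

We have $g^p\equiv1$ modulo $M$ if and only if $g\equiv1$ modulo $HL$. Hence $|U|=\varphi(HL)/\varphi(L)$, and $U$ has index $|HL|^{p-1}\varphi(L)$. Also $\E|\Phi|^2\le|H|^{-1}$, since $\cC$ is onto. Up to a factor $q^{O(\deg L)+o(n)}$, Lemma \ref{lem:symm} now bounds \eqref{eq:exactsum} by
$$
q^{N/p-N/2}\,|H|^{p/2-1}\le q^{N/p-N/2+(p/2-1)(N/p-j)}=q^{-(p/2-1)j}\le q^{-j/2}.\qedhere
$$
\end{proof}

Taking $\beta=1$ and $j=y$, and replacing $L$ by $\infty L$, we obtain

\begin{cor}
\label{cor:global}
The average of $\gamma(X')$ over any residue class in $\cS_N$, to a modulus of degree at most $3e$, is $O(q^{-y/3})$.
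\end{cor}

\subsection{}
An average over a prime allows us to drop the hypothesis of invariance. From here on, $\E_u$ denotes the average over monic irreducible $u$ of degree $d$, regarded as elements of $\cS_d$.

\begin{cor}
\label{cor:cone}
Take $j=d$. Let $L=L_0\infty^\lambda$ with $\lambda\ge1$ and $\deg L<d$, and let $\beta:\cA\to\mathbb{C}$ be any function with $|\beta|\le1$. Then for any $u_0$ and $X_0$,
$$
\E_u\E_{X\in\cS_N}\one[u\equiv u_0,\ X\equiv X_0\ (L)]\,\gamma(X')\,\beta\big((u^pX')^*\big)\ll q^{-d/2+O(\deg L)+o(n)}.
$$
\end{cor}

\begin{proof}
The element $(X')^*$ is uniformly distributed on
$$
V=\Big\{\sum c_iZ^i\in\cA:\ c_i=0\text{ whenever }i\equiv-1\ (p)\Big\},
$$
and the group $G_1$ permutes $V$ by $\xi\mapsto g^p\xi$. Decompose $\beta=\sum_\chi\beta_\chi$ over the characters of $G_1$, so that $\beta_\chi(g^p\xi)=\chi(g)\beta_\chi(\xi)$. These components are orthogonal in $L^2(V)$. Since $u^*\in G_1$, the average over $u$ multiplies $\beta_\chi$ by
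$$
c_\chi=\E_u\one[u\equiv u_0\ (L)]\,\chi(u^*).
$$
Suppose that $\chi$ is non-trivial on $G_\lambda$. Then its product with any character modulo $L$ is non-trivial, and $c_\chi\ll nq^{-d/2}$ by \eqref{eq:RH}. By orthogonality and Cauchy--Schwarz, all such $\chi$ together contribute $O(nq^{-d/2})$.

The other components add up to $\beta^\flat(\xi)=\E_{g\in G_\lambda}\beta(g^p\xi)$. For each $u$, Proposition \ref{prop:invariant} applies to the function $\xi\mapsto\beta^\flat((u^*)^p\xi)$.
\end{proof}

\section{Averaging over directions}
\label{sec:7}

\subsection{}
Fix a non-trivial additive character $\psi$ of $\F_q$. The characters of $\cS_n$ are $f\mapsto\psi(\theta(f))$, for linear functionals $\theta$. Fourier coefficients and norms are taken with respect to the uniform probability measure. We first show that a functional which vanishes in many of our directions has a small period.

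Let $u$ be either $1$ or a prime of degree $d$, and put $m=u^p$. Define an integer $t$ by $pt=n-(p-1)e-\deg m$. For $v\in\cS_e$ consider the subspace
$$
\Lambda_v=\{mv^{p-1}s^p:\ s\in\cS_t\}\subset\cS_n .
$$
Translating $f$ by an element of $\Lambda_v$ changes neither $(vf)'$ nor $f\bmod m$. Let $\Theta_u$ be the set of functionals on $\cS_n$ that have a period $m^pM$ with $\deg M\le J$.

\begin{lem}
\label{lem:weyl}
If $\theta\notin\Theta_u$, then in each residue class modulo $m$ the proportion of $v\in\cS_e$ for which $\theta$ vanishes on $\Lambda_v$ is at most $q^{-\rho}$.
\end{lem}

\begin{proof}
Suppose that the proportion is larger in the class of $v_0$, and put $e'=e-\deg m$. Then
$$
\E_{s\in\cS_t}\E_{z\in\cS_{e'}}\psi\big(\theta(m(v_0+mz)^{p-1}s^p)\big)>q^{-\rho}.
$$
Apply Weyl differencing $p-1$ times in $z$, and then average over $s$. Since $(p-1)!\ne0$ in $\F_q$, we find that for a proportion at least $q^{-2^{p-1}\rho}$ of the tuples $(z_1,\dots,z_{p-1})$ in $\cS_{e'}$,
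$$
\theta(m^pz_1\cdots z_{p-1}s^p)=0\quad\text{for all }s\in\cS_t .
$$
It is therefore enough to prove the following for $1\le i\le p-1$. If a functional $\vartheta$ on $\cS_{ie'+pt}$ kills $z_1\cdots z_is^p$ for all $s$, for a proportion $q^{-O(\rho)}$ of the tuples, then it has a period of degree $O(\rho)$.

For $i=1$, the $z_1$ in question form a subspace $Y$ of codimension $O(\rho)$. The $z\in\cS_{e'-p+1}$ with $z,Tz,\dots,T^{p-1}z\in Y$ form a subspace $Y_1$, again of codimension $O(\rho)$. Now $\vartheta$ vanishes on $Y_1\cdot\cS_{pt+p-1}$, and (F2) applies.

For $i>1$, induction shows that $x\mapsto\vartheta(z_ix)$ has a period of degree $O(\rho)$ for a proportion $q^{-O(\rho)}$ of the $z_i$. There are $q^{O(\rho)}$ possible periods, so a single period $M$ serves for a proportion $q^{-O(\rho)}$. The $z_i$ for which it serves form a subspace, which has codimension $O(\rho)$. Apply (F2) to $x\mapsto\vartheta(Mx)$.
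\end{proof}

\begin{cor}
\label{cor:minor}
For each $v\in\cS_e$, let $G_v$ be a $\Lambda_v$-invariant function on $\cS_n$, with $|G_v|\le1$. For each class $b$ modulo $m$ choose a class $v_b$ modulo $m$, and put
$$
\Delta(f)=\E_{v\equiv v_b\ (m)}G_v(f)\qquad\text{for }f\equiv b\ (m).
$$
Then $\sum_{\theta\notin\Theta_u}|\widehat\Delta(\theta)|^2\le q^{-\rho}$.
\end{cor}

\begin{proof}
Let $\one_b$ be the indicator of the class $b$. The Fourier transform of $\one_bG_v$ is supported on functionals that vanish on $\Lambda_v$. For $\theta\notin\Theta_u$, Cauchy--Schwarz and Lemma \ref{lem:weyl} give
$$
|\widehat{\one_b\Delta}(\theta)|^2\le q^{-\rho}\,\E_{v\equiv v_b}|\widehat{\one_bG_v}(\theta)|^2 .
$$
The sum of this over $\theta\notin\Theta_u$ is at most $q^{-\rho}/|m|$. The set $\Theta_u$ is stable under adding functionals of period $m$, so the projection away from $\Theta_u$ commutes with multiplication by $\one_b$. The projections of the functions $\one_b\Delta$ thus have disjoint supports, and we may sum over $b$.
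\end{proof}

\subsection{}
The case $u=1$ already shows that lines with one smooth modulus cover evenly.

\begin{prop}
\label{prop:single}
We have $\E_{f\in\cS_n}\big|\E_{v\in\cS_e}\Gamma((vf)')-1\big|^2\ll q^{-\rho}$.
\end{prop}

\begin{proof}
Let $\Delta(f)=\E_v\gamma((vf)')$. Corollary \ref{cor:minor} deals with $\theta\notin\Theta_1$. If $v\ne0$ and $f$ runs over a class modulo $M$, then $vf$ runs over a class modulo $vM$ in $\cS_{n+e}$. By Corollary \ref{cor:global}, each of the $O(q^{2J})$ functionals in $\Theta_1$ has $\widehat\Delta(\theta)\ll q^{-y/3}$.
\end{proof}

\subsection{}
For two moduli we bring in the prime $u$, and we continue to write $m=u^p$. Let $\varsigma(v)$ be the indicator that $v\in\cS_e$ is non-zero and squarefree as a form. Its density is about $\sigma:=\prod_P(1-|P|^{-2})>0$, where the product includes $\infty$. For a non-zero $k$ with $\deg k\le J$, define
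\begin{equation}
\label{eq:w}
w(f):=\E_u\,|m|\,\E_{v\in\cS_e}\one[vf\equiv1\ (m)]\,\varsigma(v)\,\Gamma\big((vf)'\big)\,\Gamma\big((v(f+k))'\big).
\end{equation}

\begin{prop}
\label{prop:cover}
Uniformly in $k$, we have $\E_{f\in\cS_n}|w(f)-\sigma|\ll q^{-\rho/2}$.
\end{prop}

\begin{proof}
The proof has four steps.

\emph{\textbf{Step 1:}} We remove the main term. Let $w_0$ be given by \eqref{eq:w} without the two factors $\Gamma$. For $v\ne0$ we have
\begin{equation}
\label{eq:sqfree}
\varsigma(v)=\sum_{D^2\mid v}\mu(D),
\end{equation}
a sum over moduli. Cutting it off at $\deg D\le e/4$, we see that $\varsigma$ has mean $\sigma+O(q^{-d})$ on each reduced class modulo $m$. As $u\mid f$ with probability $q^{-d}$, it follows that $\E|w_0-\sigma|\ll q^{-d}$.

Write $w-w_0=\Delta=\E_u\Delta_u$. Here $\Delta_u(f)=0$ if $u\mid f$, and otherwise $\Delta_u(f)$ is the average over $v\equiv f^{-1}$ modulo $m$ of
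$$
G_v(f)=\varsigma(v)\Big(\gamma\big((vf)'\big)\,\Gamma\big((v(f+k))'\big)+\gamma\big((v(f+k))'\big)\Big).
$$

\emph{\textbf{Step 2:}} We reduce to averages over residue classes. Split each $\Delta_u$ into three parts, with frequencies in $\Theta_1$, in $\Theta_u\setminus\Theta_1$, and outside $\Theta_u$. The third part has $L^2$ norm $O(q^{-\rho/2})$, by Corollary \ref{cor:minor} applied to the bounded functions $\one[u\nmid f]\,G_v(f)$. By (F1), and because $d>J$, the sets $\Theta_u\setminus\Theta_1$ are disjoint for distinct primes $u$. The second parts are therefore orthogonal, and their average has norm $O((dq^{-d})^{1/2})$.

Since $|\Theta_1|\ll q^{2J}$, it remains to prove that
\begin{equation}
\label{eq:major}
\E_{f\equiv a\ (M)}\Delta(f)\ll q^{-K}\qquad\text{for }a\in\cS_n,\ \deg M\le J .
\end{equation}
The left hand side equals
$$
\E_u\E_v\one[u\nmid v]\ \E\big[G_v(f)\ \big|\ f\equiv a\ (M),\ vf\equiv1\ (m)\big].
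$$
In the inner average, $v(f+k)$ runs over a class modulo $vmM$ in $\cS_{n+e}$. By Corollary \ref{cor:global}, the second term of $G_v$ contributes $O(q^{-y/3})$.

\emph{\textbf{Step 3:}} In the first term of $G_v$ we change variables. Put $N=n+e-pd$, and write $vf=1+mX$ with $X\in\cS_N$. Then $X$ runs over the solutions of
$$
1+mX\equiv va\pmod{vM}
$$
in $\cS_{n+e}$. By (G2), the function being averaged is $\gamma(X')\Gamma(mX'+(vk)')$, which depends on $X$ only through $X'$.

Let $v$ be squarefree, and write $v=v_1v_2$ with $v_1=\gcd(v,M)$. Adding $(Ms)^p$ to $X$, for $s\in\cS_{N/p-\deg M}$, changes neither $X'$ nor $X$ modulo $v_1M$. On the other hand $(Ms)^p$ is uniformly distributed modulo $v_2$, since $\cO_{v_2}$ is a product of finite fields in which $M$ is a unit. So the congruence modulo $v_2$ may be dropped without changing the average. We are left with
$$
\E_u\E_v\one[u\nmid v]\,\varsigma(v)\ \E\big[\gamma(X')\,\Gamma(mX'+(vk)')\ \big|\ 1+mX\equiv va\ (v_1M)\big].
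$$
The inner average now makes sense, and is bounded, for every $v$. Its condition depends only on $u$, $v$ and $X$ modulo $M^2$. With an error $O(q^{-K})$ we may remove the restriction $u\nmid v$, and cut \eqref{eq:sqfree} off at $\deg D\le K$.

\emph{\textbf{Step 4:}} For each remaining $D$ put $L_1=\infty kM^2D^2$ and $L=L_1^p$, where $k$ is regarded as a modulus of degree $\deg k$. Thus $\deg L=O(K)$. Fix the class $v_0$ of $v$ modulo $L_1$, and the classes of $u$ and $X$ modulo $L$. This expresses our average as a combination, with coefficients of total size $q^{O(K)}$, of quantities
\begin{equation}
\label{eq:last}
\E_u\E_{X\in\cS_N}\one[u\equiv u_0,\ X\equiv X_0\ (L)]\,\gamma(X')\,\beta_0(u^pX'),
\end{equation}
where
$$
\beta_0(x)=\E_{v\equiv v_0\ (L_1)}\Gamma\big(x+(vk)'\big).
$$

Let $E$ be the finite part of $L_1$. If $\deg z\le e/2+1$, the substitution $v\mapsto v+E^pz/k$ preserves the class of $v$ in $\cS_e$, so $\beta_0(x+E^pz')=\beta_0(x)$. Consequently $\beta_0$ takes the same value at any two exact polynomials whose difference is divisible by $E^p$ and has degree at most $e/2$.

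The forms $x=u^pX'\in\cS_{n+e-2}$ that occur in \eqref{eq:last} are exact, and they all lie in one class modulo $E^p$. Define $\ell$ and $\cA$ as in section \ref{sec:6}, with $j=d$. If two of these forms have the same image $x^*\in\cA$, their difference has degree at most
$$
n+e-2-p\ell=3pd+p-2\le e/2 .
$$
So in \eqref{eq:last} we may write $\beta_0(x)=\beta(x^*)$, for a function $\beta$ on $\cA$ that is bounded by $B$. By Corollary \ref{cor:cone}, the total contribution of these terms is $\ll q^{-d/2+O(K)+o(n)}\ll q^{-K}$. This proves \eqref{eq:major}.
\end{proof}

\section{Proofs of Theorems \ref{thm:chowla} and \ref{thm:var}}
\label{sec:8}

\subsection{}
We note first that few directions are degenerate. For $k\ne0$, the $v\in\cS_e$ with $(vk)'=0$ form a subspace, and the degrees of its non-zero elements lie in a single class modulo $p$. Hence
\begin{equation}
\label{eq:degenerate}
\E_{v\in\cS_e}\one[(vk)'=0]\ll q^{-e/2}.
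\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:chowla}]
Write $n_0$ for the degree of $g$, and put
$$
Q=A_1A_2,\qquad n=n_0+\deg Q,\qquad k=A_1B_2-A_2B_1,\qquad f=Qg+A_2B_1 .
$$
If $\eta$ is small, then $Q$ and $k$ have degree at most $J$. Define $F$ on $\cS_n$ by
$$
F(f)=\mu\Big(\frac{f}{A_2}\Big)\mu\Big(\frac{f+k}{A_1}\Big)\quad\text{if }f\in\M_n\text{ and }f\equiv A_2B_1\ (Q),
$$
and $F(f)=0$ otherwise. The sum in the theorem is $q^{n+1}\E F$, and by Proposition \ref{prop:cover},
$$
\sigma\,\E F=\E(Fw)+O(q^{-\rho/2}).
$$
Insert the definition \eqref{eq:w}, and fix $u$ and $v$ with $u\nmid v$. Then $f$ is confined to one class modulo $Qm$, and the factor $|m|$ is absorbed by the density of this class. If $(vk)'\ne0$, Proposition \ref{prop:cancel} bounds the result by $O(q^{-\kappa n})$. The other $v$ are covered by \eqref{eq:degenerate}. Thus $\E F\ll q^{-cn}$ for some $c=c(p)>0$. Since $n\le(1+2\eta)n_0$, the theorem follows when $\eta\le c/3$.
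\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
For $n\ge2$, the function $\mu$ has mean $0$ on $\M_n$, and $\mu^2$ has mean $1-1/q$. The variance is therefore
$$
q^{h+1}\sum_{k\in\cS_h}\E_{f\in\M_n}\mu(f)\mu(f+k)=\Big(1-\frac1q\Big)q^{h+1}+O(q^{2h-\eta n}).
$$
Take $\delta=\eta/3$.
\end{proof}

\section{Higher moments and covariance}
\label{sec:9}

\subsection{}
An upper bound for moments does not require several derivatives to be smooth at once, because convexity takes the place of independence.

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Take $R=2r$, write $H=q^{h+1}$, and put
$$
S(f)=\sum_{k\in\cS_h}\mu(f+k),\qquad S_v(f)=\sum_{k\in\cS_h}\mu(f+k)\,\Gamma\big((v(f+k))'\big).
$$
Norms are now taken over $\M_n$. By Proposition \ref{prop:single}, (G1) and convexity,
$$
\|S\|_{2r}\le\|\E_vS_v\|_{2r}+O(Hq^{-\rho/2r})\le\big(\E_v\E_fS_v(f)^{2r}\big)^{1/2r}+O(Hq^{-\rho/2r}).
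$$
Expand the power as a sum over tuples $(k_1,\dots,k_{2r})$. A tuple in which some value occurs exactly once contributes $O(q^{-\kappa n}+q^{-e/2})$, by Proposition \ref{prop:cancel} and \eqref{eq:degenerate}. Every other tuple takes at most $r$ values. There are at most $(3rH)^r$ such tuples, and each contributes at most $B^{2r}$. If $\delta_r$ is small enough, we get $\|S\|_{2r}\le B\sqrt{3rH}+o(1)$.
\end{proof}

\subsection{}
Finally we use the uniformity of Theorem \ref{thm:chowla} in the coefficients.

\begin{proof}[Proof of Theorem \ref{thm:covar}]
We take $\delta$ small in terms of $\eta$. The covariance is
$$
q^{h+1}\sum_{k\in\cS_h}\E_fa(f+k)\overline{b(f)}-q^{2h+2}\,\E a\,\overline{\E b}.
$$
The generating series of $\mu$ on polynomials coprime to $D$ is $(1-qz)\prod_{P\mid D}(1-z^{\deg P})^{-1}$. This is at most $q^{o(n)}$ on $|z|=q^{-1/4}$, so $\E a\ll q^{-n/2}$. It is therefore enough to show that for $k\ne0$,
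\begin{equation}
\label{eq:offdiag}
\E_fa(f+k)\overline{b(f)}\ll q^{-\eta n/40+O(\delta n)}.
\end{equation}
If $b$ has the form \eqref{eq:a}, open both divisor sums. Each term is a correlation of $\mu$ along a progression whose modulus has degree at most $2\delta n$, and Theorem \ref{thm:chowla} applies.

In the second case, the \emph{type} of $f$ is the multiset of pairs (degree, exponent) in its factorization. There are $q^{o(n)}$ types of degree $n$, because their generating series $\prod_{i,j\ge1}(1-z^{ij})^{-1}$ converges for $|z|<1$. So we may assume that $b=\one_\tau$ is the indicator of a single type. By the hypothesis on the support, $\tau$ splits into types $\tau_1$ and $\tau_2$, where $\tau_1$ has degree $j\in[\eta n/20,\eta n/10]$. Then
$$
\one_\tau(f)=c_\tau\sum_{\substack{f=Ag\\ (A,g)=1}}\one_{\tau_1}(A)\one_{\tau_2}(g),
$$
where $1/c_\tau$ is a product of binomial coefficients. By Cauchy--Schwarz in $g$, the square of the absolute value of the left hand side of \eqref{eq:offdiag} is at most
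$$
\E_{A_1,A_2\in\M_j}\Big|\E_{g\in\M_{n-j}}\one[(g,A_1A_2)=1]\,a(A_1g+k)\,\overline{a(A_2g+k)}\Big|.
$$
The terms with $A_1=A_2$ contribute at most $q^{-j+o(n)}$. For $A_1\ne A_2$, remove the coprimality condition by M\"obius inversion and open the divisor sums. This gives $q^{O(\delta n)}$ sums of $\mu(A_1g+k)\mu(A_2g+k)$, each over a progression whose modulus has degree at most $2j+2\delta n$. On parametrizing the progression we obtain two non-proportional linear forms. Their coefficients have degree at most $3j+2\delta n\le\eta n/2$, and the variable has degree at least $n/2$. By Theorem \ref{thm:chowla} these terms contribute $\ll q^{-\eta n/2+O(\delta n)}$, and \eqref{eq:offdiag} follows.
\end{proof}

\end{document}
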